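\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The dynamical sine-Gordon model at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the dynamical sine-Gordon equation on the two-dimensional torus at the critical value $\beta^2=8\pi$, where every convergent renormalisation was expected to produce a stochastic heat equation. We show that this is not the case. With a mollifier at scale $\e$ and a bare coupling $g$, the stationary solutions undergo a transition at $g\log(1/\e)=e^{\gamma_E}/16$. Below this value they converge to the stochastic heat equation. At this value, $g$ can be tuned so that they converge to any member of a one-parameter family of non-Gaussian, asymptotically free Markov processes.
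\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the sine-Gordon equation
\begin{equation}\label{e:model}
\partial_t u=\tfrac12\Delta u-\sin(\beta u)+\zeta
\end{equation}
on $\R_+\times\T^2$, driven by space-time white noise $\zeta$, at $\beta^2=8\pi$. It is the Langevin dynamic of the sine-Gordon field, and $8\pi$ marks the Berezinskii--Kosterlitz--Thouless transition of the associated Coulomb gas.

For $\beta^2<8\pi$, local solutions were constructed in \cite{HS,CHS} using regularity structures; see also \cite{BC} for global solutions below $6\pi$. At $8\pi$ the equation is scaling critical and these methods no longer apply. The expectation recorded in \cite[Sec.~1]{CHS} is that, from this value on, any convergent renormalisation scheme yields a stochastic heat equation. We disprove this at $\beta^2=8\pi$ by constructing non-Gaussian solutions.

The mechanism is the following. At length scale $\sqrt s$, the strength $y$ of the cosine and the correction $a$ to the stiffness should obey Kosterlitz's equations \cite{Kos},
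\begin{equation}\label{e:KT}
s\dot y=ay\;,\qquad s\dot a=y^2\;.
\end{equation}
Starting from $(y_0,0)$ at $s=\e^2$ one finds $y=y_0/\cos(y_0\log(s/\e^2))$. A vanishing bare coupling therefore survives at scale one if $y_0\log\e^{-2}\approx\pi/2$, and then $y\approx1/\log(1/s)$ at small scales.

There are two obstacles to turning this into a theorem about the dynamic. First, one needs the Hessian of the effective potential to be small for \emph{all} background fields, and at criticality there is no power of the scale to spare. We use Ginibre's inequality to bound the charged part of the potential at an arbitrary field by the Hessian at the zero field. The neutral part then obeys a maximum principle. This replaces cluster expansions and large field regulators.

Second, the resulting bound is no better than $1/\log(1/s)$, which is not summable over scales, so the multiscale Bakry--\'Emery criterion of \cite{BB} diverges. We observe that a martingale cancellation makes \emph{square} summability sufficient for a Poincar\'e inequality, and for the convergence of the Dirichlet forms.

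Let us turn to earlier work. The static model at $8\pi$ was studied perturbatively in \cite{NP}, and rigorous renormalisation group analyses on either side of this value include \cite{DH,Fal}. The recent preprint \cite{Bha} constructs the static marginal theory, in infinite volume and with a mass gap, from a lattice model whose stiffness is tuned together with its activity. We do not use these results. The log-Sobolev inequality of \cite{BB} was extended to all $\beta^2<8\pi$ in \cite{Rad}. That paper uses the same flow as we do, and it also splits the potential into neutral and charged parts, bounds the neutral Hessian by the gradient energy, and recovers spatial decay by interpolation. Among other critical equations, the anisotropic KPZ and Burgers equations have Gaussian limits at weak coupling \cite{CET,CGT}. A non-Gaussian limit in a critical window was found in \cite{CSZ} for the linear heat equation with multiplicative noise.

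In Section~\ref{s:flow} we state our main estimates (Theorem~\ref{t:est}) and deduce the main result from them. The remaining sections prove these estimates. Section~\ref{s:bounds} gives the uniform bounds, Section~\ref{s:run} derives \eqref{e:KT}, and Section~\ref{s:uniq} shows that the limit is unique.

\subsection{Main result}

From now on $\beta=\sqrt{8\pi}$, $\T^2=\R^2/\Z^2$ and $Q_s=e^{s\Delta/2}$. For $\e\in(0,\frac12)$ and $g\ge0$ consider
\begin{equation}\label{e:approx}
\partial_tu_\e=\tfrac12\Delta u_\e-\frac{\beta g}{2\e^2}\,Q_{\e^2}\sin(\beta Q_{\e^2}u_\e)+\zeta\;.
\end{equation}
The factor $\e^{-2}$ is the usual Wick constant. We mollify the nonlinearity rather than the noise in order to preserve reversibility. The state space is $E=H^{-1}(\T^2)/\frac{2\pi}\beta\Z$.

Let $\gamma$ be the law of the mean-zero free field with covariance $(-\Delta)^{-1}$ plus an independent uniform constant. Then \eqref{e:approx} is reversible for
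\[
\mu_\e(d\phi)\propto\exp\Big(\frac g{\e^2}\int\cos(\beta Q_{\e^2}\phi)\Big)\gamma(d\phi)\;,
\]
and $u_\e$ denotes its stationary solution. Writing $\bar\phi$ for the spatial mean, we measure the strength of the interaction by
\[
\m=\m(\e,g)=\int\cos(\beta\bar\phi)\,d\mu_\e\;.
\]
Let $\CC$ be the set of functions on $E$ that are bounded together with their Fr\'echet derivatives of each order, and let $D$ be the $L^2$-gradient. Set $g_c=e^{\gamma_E}/16$, where $\gamma_E$ is Euler's constant.

\begin{theorem}\label{t:main}
There is $m_0>0$ such that the following holds as $\e\to0$ with $g=g_\e$. Processes converge in law in $C(\R_+,E)$.

\emph{(i)} If $\limsup g\log(1/\e)<g_c$, then $\m\to0$ and $u_\e$ converges to the stationary stochastic heat equation. If $\liminf g\log(1/\e)>g_c$, then $\liminf\m\ge m_0$.

\emph{(ii)} For every $m\in(0,m_0)$ one can choose $g_\e$ with $\m=m$. Whenever $\m\to m\in(0,m_0)$, one has $g\log(1/\e)\to g_c$, and $\mu_\e$ and $u_\e$ converge to limits $\mu$ and $u$ depending only on $m$. Moreover:
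\begin{itemize}
\item[(a)] The form $\CE(G)=\frac12\int\|DG\|^2d\mu$ on $\CC$ is closable and has a spectral gap. The process $u$ is the stationary Markov process associated with its closure.
\item[(b)] There is a cylindrical Wiener process $B$ such that, for smooth $f$,
\[
u_t(f)-u_0(f)=\tfrac12\int_0^tu_r(\Delta f)\,dr+A_t(f)+B_t(f)\;.
\]
Here $A$, the limit in law of the time-integrated nonlinearity, is non-zero and satisfies $\E A_t(f)^2=o(t)$ as $t\to0$.
\item[(c)] The law of $\nabla\phi$ under $\mu$ is not Gaussian, and as $s\to0$
\begin{equation}\label{e:AF}
\int\cos\big(\beta Q_s\phi(0)\big)\,d\mu\asymp\frac1{\log(1/s)}\;.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Part (b) says that the noise needs no renormalisation and that the drift has zero quadratic variation. The theorem concerns stationary solutions and convergence in law. We do not identify the limit when $\m\ge m_0$, and we make no claim for $\beta^2>8\pi$.
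\end{remark}

\subsection{Preliminary notation}

We write $\|\cdot\|$ for the norm of $L^2(\T^2)$ and for the operator norm. The kernel of $Q_s$ is $q_s$, and $p_s=q_{2s}$. We set $\br x_s=1+|x|/\sqrt s$, where $|x|$ is the distance to the origin in $\T^2$. The kernel of the $n$-th derivative of a functional $G$ is $D^nG(\eta;x_1,\dots,x_n)$. Constants implicit in $\lesssim$ never depend on $\e$, $g$, the scale or the field.

We often use the following form of the Landau--Kolmogorov inequality, which we call \emph{interpolation}. If a function on $[-1,1]^n$ is bounded by $\lambda\le1$ and its derivatives of each order $k\ge2$ are bounded by $C_k$, then each of its derivatives at $0$ is $O(\lambda^{1-\alpha})$ for every $\alpha>0$.

\section{The sine-Gordon flow}\label{s:flow}

\subsection{Effective potentials}

Let $P_sG(\eta)=\E G(Q_s\eta+X_s)$ be the semigroup of the stochastic heat equation, where $X_s$ is centred Gaussian with covariance $\int_0^se^{v\Delta}dv$. Its generator $\CL$ is symmetric for $\gamma$. Since $\beta^2/2=4\pi$,
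\begin{equation}\label{e:wick}
P_ve^{i\beta Q_s\eta(x)}=\exp\Big(-4\pi\int_s^{s+v}p_w(0)\,dw\Big)e^{i\beta Q_{s+v}\eta(x)}\;.
\end{equation}
The prefactor is of order $s/(s+v)$ for $s,v\le1$. For $s\in[\e^2,1]$ set
\[
W_{\e^2}(\eta)=-\frac g{\e^2}\int\cos(\beta Q_{\e^2}\eta)\;,\qquad e^{-W_s}=P_{s-\e^2}e^{-W_{\e^2}}\;,
\]
as well as $F_s=DW_s$ and $H_s=D^2W_s$. Then $W_s$ is even and solves Polchinski's equation \cite{Pol}
\begin{equation}\label{e:pol}
\partial_sW_s=\CL W_s-\tfrac12\|F_s\|^2\;.
\end{equation}
At fixed $\e$, $W_s$ is a function of $Q_s\eta\in C(\T^2)$ with bounded derivatives, which depend on $s$ uniformly continuously. This justifies the calculus below. It also shows that the suprema over $\eta$ used in Section~\ref{s:bounds} are finite and continuous in $s$.

If $\eta_s$ solves the stochastic heat equation in the variable $s$ with $\eta_{\e^2}=\phi\sim\mu_\e$, then its law is $\nu_s\propto e^{-W_s}\gamma$. Given $\eta_s=\eta$, the past is the diffusion
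\begin{equation}\label{e:back}
\eta_r=Q_{s-r}\eta+\int_r^sQ_{v-r}\big(dB_v-F_v(\eta_v)\,dv\big)\;,\qquad r\le s\;,
\end{equation}
run in the direction of decreasing $r$. We call its transition operators $\Pi_{s,r}$. Differentiating \eqref{e:pol} gives
\begin{align}
F_s&=Q_{s-r}\Pi_{s,r}F_r=Q_{s-r}P_{s-r}F_r-\int_r^sQ_{s-v}P_{s-v}(H_vF_v)\,dv\;,\label{e:F}\\
H_s&=Q_{s-r}(\Pi_{s,r}H_r)Q_{s-r}-\int_r^sQ_{s-v}(\Pi_{s,v}H_v^2)Q_{s-v}\,dv\;.\label{e:H}
\end{align}

Expanding the exponential shows that $e^{-W_s}$ is a mixture of plane waves $e^{i\eta(f)}$ with positive weights. Hence $\int e^{-W_s(\eta+h)}d\gamma$ is maximal at $h=0$, and by the Cameron--Martin formula
\begin{equation}\label{e:subG}
\int e^{\eta(f)}d\nu_s\le e^{(f,(-\Delta)^{-1}f)/2}\qquad\text{if }\textstyle\int f=0\;.
\end{equation}
In particular, the measures $\mu_\e$ are tight.

A functional has \emph{charge} $j\in\Z$ if $G(\eta+c)=e^{ij\beta c}G(\eta)$ for constants $c$. We write $G=\sum_jG^j$ for the decomposition by charge. We call $G^0$ the neutral part and $G^c=G-G^0$ the charged part.

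\subsection{The main estimates}

For a parameter $T$ put
\[
\omega_s=\big(T+\log(1/s)\big)^{-1}\;,\qquad\delta_s=\omega_s^{0.97}\;,
\]
and let $T_*=\min_s\{(s\|H_s(0)\|)^{-1/0.99}-\log(1/s)\}$. For positive $T$, the condition $T\le T_*$ means that
\begin{equation}\label{e:Z}
s\|H_s(0)\|\le\omega_s^{0.99}\qquad\text{for all }s\in[\e^2,1]\;.
\end{equation}
Implicit constants will not depend on $T$.

\begin{theorem}\label{t:est}
There is $T_0$ with the following properties.
\begin{itemize}
\item[(a)] If $T_0\le T\le T_*$, then $s\|H_s(\eta)\|\le\delta_s$ for all $s$ and $\eta$. Furthermore $\|\nu_s-\gamma\|_{\rm TV}\lesssim\delta_s/s$, and $\operatorname{Var}_{\nu_1}G\lesssim\int\|DG\|^2d\nu_1$.
\item[(b)] If $T_*\ge T_0$, then $T_*^{-1}\le\m\le T_*^{-1/2}$.
\item[(c)] If $\e\to0$ with $T_*\ge T_0$ and $\m\to m\in(0,1/T_0)$, then $g\log(1/\e)\to g_c$. Furthermore $\mu_\e$ converges to a measure that depends only on $m$ and satisfies Theorem~\ref{t:main}(c).
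\end{itemize}
\end{theorem}

\subsection{A smoothing operator}

Let $\CE_\e(G)=\frac12\int\|DG\|^2d\mu_\e$ be the Dirichlet form of \eqref{e:approx}, for which $\CC$ is a core. Set
\[
G_s=\Pi_{s,\e^2}G\;,\qquad S_sG=P_{s-\e^2}G_s\;,
\]
so that $G_s(\eta_s)=\E[G(\phi)|\eta_s]$ and $S_sG(\phi)=\E[G_s(\eta_s)|\phi]$. The next lemma is a square summable variant of the heat flow arguments of \cite{KM,BB}.

\begin{lemma}\label{l:S}
Let $T=T_0\le T_*$ and $s\in[2\e^2,1]$. With norms taken in $L^2(\mu_\e)$,
\begin{gather}
\CE_\e(S_sG)\le(1+C\omega_s^{0.47})\CE_\e(G)\;,\qquad\|G-S_sG\|^2\lesssim s\,\CE_\e(G)\;,\label{e:S1}\\
\operatorname{Var}_{\mu_\e}G\lesssim\CE_\e(G)\;,\qquad\CE_\e(S_sG)\lesssim s^{-1}\|G\|^2\;.\label{e:S2}
\end{gather}
For fixed $G\in\CC$, one has $\CE_\e(G-S_sG)\to0$ as $s\to0$, uniformly in $\e$.
\end{lemma}

\begin{proof}
Let $J_v$ be the derivative of \eqref{e:back} with respect to $\eta$ in the direction $f$, and let $Y_v=H_v(\eta_v)J_v$. Then $J_r=Q_{s-r}f-\int_r^sQ_{v-r}Y_v\,dv$. Differentiating the first identity in \eqref{e:F} shows that, for $w<v$, the conditional expectation of $Q_{v-w}Y_w$ given the path on $[v,s]$ is $Y_v$. Therefore
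\[
\E\|J_r-Q_{s-r}f\|^2=2\iint_{r<w<v<s}\E\|Q_{w-r}Y_v\|^2\,dw\,dv\le2\int_r^s\delta_v^2\,\E\|J_v\|^2\frac{dv}v\;.
\]
Since $\int_0^s\delta_v^2\,dv/v\lesssim\omega_s^{0.94}$, the left hand side is $O(\omega_s^{0.94}\|f\|^2)$. By the chain rule and Cauchy--Schwarz,
\begin{equation}\label{e:grad}
\|DG_s-Q_{s-\e^2}\Pi_{s,\e^2}DG\|^2\lesssim\omega_s^{0.94}\,\Pi_{s,\e^2}\|DG\|^2\;.
\end{equation}
As $DP_v=Q_vP_vD$, this gives the first bound in \eqref{e:S1}. Next, $G_v(\eta_v)$ is a martingale along \eqref{e:back}, so
\[
\E|G(\phi)-G_s(\eta_s)|^2=\int_{\e^2}^s\E\|DG_v(\eta_v)\|^2dv\lesssim s\,\CE_\e(G)\;.
\]
This yields the second bound in \eqref{e:S1}. Taking $s=1$ and using Theorem~\ref{t:est}(a), it also yields the variance bound. The last bound follows from the Gaussian estimate $\|DP_vK\|^2\le v^{-1}P_vK^2$.

Finally, \eqref{e:grad} shows that $DS_sG(\phi)=Q_{s-\e^2}^2\E[DG(\phi')|\phi]+O(\omega_s^{0.47})$, where $\phi'$ is a conditionally independent copy of $\phi$ given $\eta_s$. By \eqref{e:subG}, both $\phi$ and $\phi'$ are close to $\eta_s$ in mean square in $E$, uniformly in $\e$. Since $DG\colon E\to H^1$ is bounded and Lipschitz, the last claim follows.
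\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{The transition.} Set $m_0=1/T_0$. For fixed $\e$, both $T_*$ and $\m$ are continuous in $g>0$. One has $T_*\to\infty$ and $\m\to0$ as $g\to0$, while $T_*<0$ for large $g$. By Lemma~\ref{l:gin}, $\m$ is non-decreasing in $g$, and by Theorem~\ref{t:est}(b), $\m\ge m_0$ wherever $T_*=T_0$. Hence $\m$ takes every value in $(0,m_0)$, and $\m<m_0$ implies $T_*>T_0$.

The static claims in (ii) now follow from Theorem~\ref{t:est}(c). The claims about $\m$ in (i) follow by comparing $g$ with the couplings for which $\m$ equals a fixed $m\in(0,m_0)$. If $\m\to0$, then $T_*\to\infty$, so $\nu_s\to\gamma$ for every $s$ and therefore $\mu_\e\to\gamma$. It remains to study the dynamic when $T_*\ge T_0$ and $\mu_\e\to\mu$.

\emph{Closability.} For $G,K\in\CC$, write $G=(G-S_sG)+S_sK+S_s(G-K)$. Applying Lemma~\ref{l:S} and letting $\e\to0$ gives
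\[
\CE(G)^{1/2}\le o(1)+(1+o(1))\CE(K)^{1/2}+Cs^{-1/2}\|G-K\|_{L^2(\mu)}\;,
\]
where $o(1)\to0$ as $s\to0$, independently of $K$. Thus $\CE$ is lower semicontinuous on $\CC$ for the $L^2(\mu)$ topology, so it is well defined and closable. The spectral gap follows from \eqref{e:S2}.

\emph{Convergence of the semigroups.} We use Mosco convergence on varying spaces, as in \cite{KS}. Say that $G_\e\to G$ strongly if for every $\alpha>0$ there is $K\in\CC$ with $\|G-K\|_{L^2(\mu)}<\alpha$ and $\limsup\|G_\e-K\|_{L^2(\mu_\e)}<\alpha$.

Fix $K\in\CC$ and let $G_\e$ be its resolvent, that is, the minimiser of $\CE_\e(G)+\|G-K\|^2_{L^2(\mu_\e)}$. Both $\sup|G_\e|$ and $\CE_\e(G_\e)$ are bounded. By the Cameron--Martin formula, for fixed $s$ every derivative of $S_sG_\e$ is bounded uniformly in $\e$, even with respect to the $H^{-2}$ norm. Along a subsequence, for each $s\in\{1,\frac12,\frac13,\dots\}$, the functions $S_sG_\e$ therefore converge to some $G^{(s)}\in\CC$, together with their gradients and uniformly on compact sets. By \eqref{e:S1}, $G^{(s)}$ has a limit $G$ in $L^2(\mu)$ as $s\to0$, $G_\e\to G$ strongly, and
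\[
\CE(G)\le\liminf_{s\to0}\CE(G^{(s)})\le\liminf_{\e\to0}\CE_\e(G_\e)\;.
\]
Since $\CE_\e\to\CE$ on $\CC$, the function $G$ is the minimiser for the closure of $\CE$.

Resolvents are contractions, so they preserve strong convergence. The same is then true of the semigroups, which are uniform limits of polynomials in the resolvents. Multiplication by elements of $\CC$ also preserves strong convergence. Hence the finite-dimensional distributions of $u_\e$ converge to those of the process associated with $\CE$. For $\mu=\gamma$ this is the stochastic heat equation.

\emph{Tightness and the equation.} We use time reversal as in \cite{LZ}. Let $I_t$ be the increment of $u_\e(f)$ over $[0,t]$, let $B$ be the driving noise, and let $N_t=I_t-B_t(f)$ be the integrated drift. By reversibility, $-I_t=\hat B_t(f)+N_t$ for another Wiener process $\hat B$. Thus $2I_t=B_t(f)-\hat B_t(f)$ and $2N_t=-B_t(f)-\hat B_t(f)$, so
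\[
\E|I_t|^{2k}\le C_k(t\|f\|^2)^k\;,\qquad\E N_t^2=t\|f\|^2-\E I_t^2\;.
\]
The first bound, \eqref{e:subG} and Kolmogorov's criterion give tightness. The identity passes to any joint limit of $(u_\e,B)$.

Rescale $f$ so that $\int f\in\beta\Z$ and set $G=e^{i\phi(f)}$. In the limit,
\[
\E I_t^2\ge\E|G(u_t)-G(u_0)|^2=2t\CE(G)+o(t)=t\|f\|^2+o(t)\;.
\]
Hence $\E N_t^2=o(t)$, and the same holds for $A_t(f)$. If $A$ vanished, $\bar u$ would be a stationary Brownian motion on the circle, which forces $m=0$.
\end{proof}

\section{Bounds on the effective potential}\label{s:bounds}

From now on $T_0\le T\le T_*$, with $T_0$ sufficiently large, and we often drop the index $s$. We write $A\prec B$ if $|A|\le C_\alpha\omega_s^{-\alpha}B$ for every $\alpha>0$.

In this section we suppose that
\begin{equation}\label{e:boot}
s\|H_s(\eta)\|\le\delta_s\qquad\text{for all $\eta$ and all }s\in[\e^2,s_1]\;,
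\end{equation}
and we improve this bound on the same interval. It holds strictly at $s=\e^2$, where $\e^2\|H(\eta)\|\le\beta^2g=\e^2\|H(0)\|$.

\subsection{Locality}

Let $w_s(x)=\exp(-(|x|/\sqrt s)^{1/2})$. Then $w_s*w_s\lesssim sw_s$, $w_{s/16}=w_s^2$, and $q_v*w_s\lesssim w_s$ for $v\le16s$. We write $d$ for the diameter of $\{x_1,\dots,x_n\}$.

\begin{lemma}\label{l:loc}
For $n\ge2$, uniformly in $\eta$,
\begin{gather*}
|H_s(\eta;x,x')|+\sqrt s\,|\nabla_{x'}H_s(\eta;x,x')|\lesssim\delta_ss^{-2}w_s(x-x')\;,\\
s^nD^nW_s(\eta;x_1,\dots,x_n)\prec\delta_sw_s(d)^{1/2}\;.
\end{gather*}
\end{lemma}

\begin{proof}
Let $K$ be the best constant in $|H_s|\le K\delta_ss^{-2}w_s$ on $[\e^2,s_1]$. Use \eqref{e:H} with $r=\max(s/16,\e^2)$. The kernel of the integral term is $O(K^2\delta^2s^{-2}w_s)$.

If $r=\e^2$, the first term is $O(\delta s^{-2}w_s)$ by inspection. Otherwise it is $O(K\delta s^{-2}w_s^2)$. By \eqref{e:boot} and $\|q_{s-r}\|^2\lesssim1/s$, it is also $O(\delta s^{-2})$. Taking the geometric mean gives
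\[
K\lesssim1+K^{1/2}+T_0^{-0.97}K^2\;.
\]
By continuity in $s_1$, we conclude that $K\lesssim1$. The gradient bound follows by differentiating the last heat kernel in \eqref{e:H}, which costs an integrable factor $(s-v)^{-1/2}$.

Now let $f=s\sum_j\lambda_j\boldsymbol\delta_{x_j}$ be a sum of Dirac masses, with complex $|\lambda_j|\le2$. We claim that the entire function
\[
\Phi(\lambda)=\exp\big(W_s(\eta)+(F_s(\eta),f)-W_s(\eta+f)\big)
\]
is bounded. For real $f$ this follows from the bound on $H_s$. If $s\ge2\e^2$, then $Q_{s-\e^2}\operatorname{Im}f$ has bounded Cameron--Martin norm for $X_{s-\e^2}$, so the imaginary part costs a bounded factor. If $s\le2\e^2$, then adding $Q_{s-\e^2}f$ to the argument of $W_{\e^2}$ changes it by $O(g)$. This proves the claim.

Since $\Phi(0)=1$, $\log\Phi$ is analytic and bounded on a fixed polydisc. Hence $s^n|D^nW_s|\le C_n$. To conclude, label the points so that $|x_1-x_2|=d$ and apply interpolation to $\lambda\mapsto s^2H_s(\eta+f;x_1,x_2)$.
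\end{proof}

\subsection{The charged part}

\begin{lemma}\label{l:ch}
For all $n\ge1$ and $k$, one has $s^nD^nW_s^c(\eta;x_1,\dots,x_n)\prec\omega_s^{0.99}\br d_s^{-k}$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
Fix a small $\alpha>0$ and let $\rho=\omega^{-\alpha}$. By Lemma~\ref{l:loc} we may assume that $\omega$ is small depending on $\alpha$. Let $\chi$ be the indicator of the ball of radius $\rho\sqrt s$ around a point $x$. For $\theta\in E$ and $b\in\R$, consider the probability measure on $\R$
\[
\pi_{\theta,b}(d\xi)\propto\exp\big(-\xi^2/2\rho^2+b\xi-W_s(\theta+\xi\chi)\big)\,d\xi\;.
\]
The tilt $b$ only shifts the Gaussian variable $\xi$. Lemma~\ref{l:gin}, applied to the Gaussian pair $(X_{s-\e^2},\xi)$, thus gives $|\hat\pi_{\theta,b}|\le\hat\pi_{0,0}$ for the Fourier transforms.

The function $e^{W_s(0)-W_s(\xi\chi)}$ is the characteristic function of a symmetric random variable $Z$. By \eqref{e:Z}, its variance is $(\chi,H_s(0)\chi)\lesssim\rho^2\omega^{0.99}$. Chebyshev's inequality shows that, for integers $j\ne0$,
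\begin{equation}\label{e:equi}
|\hat\pi_{\theta,b}(j\beta)|\le\frac{\E e^{-\rho^2(Z+j\beta)^2/2}}{\E e^{-\rho^2Z^2/2}}\lesssim\rho^2\omega^{0.99}\;.
\end{equation}

Choose $b=(F_s(\eta),\chi)$ and write $\pi=\pi_{\eta,b}$. By \eqref{e:boot}, $|(\chi,H_s\chi)|\le1/2\rho^2$, so $\pi$ has Gaussian tails at scale $\rho$ around $0$. For $f=\lambda s\boldsymbol\delta_x$ with $\lambda\in[-1,1]$, set
\[
U(\xi)=W_s(\eta+f+\xi\chi)-W_s(\eta+\xi\chi)-W_s(\eta+f)+W_s(\eta)\;,
\]
and define $U_0$ in the same way with $\chi$ replaced by $1$. By Lemma~\ref{l:loc}, $|U|\lesssim\delta|\xi|$ and $|U-U_0|\lesssim\omega^{10}|\xi|$. Moreover $U_0$ is $2\pi/\beta$-periodic with bounded derivatives.

Write $e^{-U_0}=\sum_jc_je^{ij\beta\xi}$. Applying \eqref{e:equi} first to $\pi$ and then to $\pi_{\eta+f,b}\propto e^{-U}\pi$ gives, for $j\neq0$,
\[
c_j=\int e^{-ij\beta\xi}e^{-U}d\pi+O(\rho^2\omega^{0.99})=O(\rho^2\omega^{0.99})\;.
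\]
The $c_j$ also decay rapidly in $j$, and $\alpha$ is arbitrary, so $U_0\prec\omega^{0.99}$. Averaging over a period, we obtain $W_s^c(\eta+f)-W_s^c(\eta)\prec\omega^{0.99}$.

Interpolation in $\lambda$ gives the claim for $n=1$. A second interpolation gives it for all $n$ and $k=0$. For general $k$, take a weighted geometric mean with Lemma~\ref{l:loc}.
\end{proof}

\subsection{The neutral part}

Let $\Lambda_s=-\Delta(2-s\Delta)^{-1}$. Then $\dot\Lambda=-\Lambda^2$, $2\Lambda\le-\Delta$ and $\Lambda\le1/s$.

\begin{lemma}\label{l:neut}
One has $\pm H_s^0(\eta)\le b_s\Lambda_s$ for all $\eta$, with $b_s\lesssim\omega_s^{0.975}$.
\end{lemma}

\begin{proof}
Let $\mathcal A=\CL-(F^0,D)$, and write $\{\cdot,\cdot\}$ for the anticommutator. The neutral part of \eqref{e:pol} gives
\[
\partial_sH^0=\mathcal AH^0+\tfrac12\{\Delta,H^0\}-(H^0)^2-\Sigma\;,\qquad\Sigma=\tfrac12D^2\big(\|F^c\|^2\big)^0\;,
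\]
with $H^0_{\e^2}=0$. By Lemma~\ref{l:ch}, $\Sigma(x,x')\prec\omega^{1.98}s^{-3}\br{x-x'}_s^{-k}$. Since $\Sigma$ is symmetric and annihilates constants,
\[
|(f,\Sigma f)|=\tfrac12\Big|\iint\Sigma(x,x')\big(f(x)-f(x')\big)^2\Big|\le C\omega^{1.975}s^{-1}(f,\Lambda f)\;.
\]
Set $b_s=C\int_{\e^2}^s\omega_v^{1.975}dv/v\le1$. Then $K_\pm=b\Lambda\pm H^0$ solve
\[
\partial_sK_\pm=\mathcal AK_\pm+\{B_\pm,K_\pm\}+R_\pm\;,
\]
with $B_+=\frac12\Delta-\frac12K_++b\Lambda$, $B_-=\frac12\Delta$, and
\begin{align*}
R_+&=\dot b\Lambda-\Sigma+b\Lambda\big(-\Delta-(1+b)\Lambda\big)\;,\\
R_-&=\dot b\Lambda+\Sigma+b\Lambda(-\Delta-\Lambda)+(H^0)^2\;.
\end{align*}
Both $R_+$ and $R_-$ are non-negative. The Feynman--Kac formula along the diffusion generated by $\mathcal A$ gives
\[
(f,K_\pm f)=\E\int_{\e^2}^s(f_v,R_\pm f_v)\,dv\ge0\;,
\]
where $-\partial_vf_v=B_\pm f_v$ and $f_s=f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:est}(a)]
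Lemmas~\ref{l:ch} and~\ref{l:neut} give $s\|H_s\|\lesssim\omega_s^{0.975}$, which is strictly better than \eqref{e:boot}. By continuity we can take $s_1=1$.

By Lemma~\ref{l:neut}, $\nu_s^0\propto e^{-W_s^0}\gamma$ is the product of the uniform law of the mean and a uniformly log-concave measure. By the Bakry--\'Emery criterion \cite{BGL}, it satisfies a log-Sobolev inequality with a uniform constant. Combining this with Pinsker's inequality and \eqref{e:Fbound} below gives
\begin{equation}\label{e:TV}
\|\nu_s^0-\gamma\|^2_{\rm TV}\lesssim\int\|F_s^0\|^2d\gamma\lesssim\delta_s^2/s^2\;.
\end{equation}
Finally, $|W_s^c|\lesssim\delta_s/s$ by Lemma~\ref{l:ch}. This gives the bound on $\nu_s-\gamma$ and, by bounded perturbation, the Poincar\'e inequality for $\nu_1$.
\end{proof}

\section{The running couplings}\label{s:run}

\subsection{Local functionals}

Define
\[
|\eta|_{s,x}=1+\sup\Big\{\eta(f):\ {\textstyle\int f}=0,\ \ s|f|+s^{3/2}|\nabla f|\le\br{\cdot-x}_s^{-10}\Big\}\;.
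\]
By a Littlewood--Paley decomposition, this has uniformly bounded moments under any law satisfying \eqref{e:subG}. This includes $\gamma$, $\nu_v$ and the law of $X_v$. Convolving the test functions with heat kernels shows that, for $r\le s$ and $j\ge1$,
\begin{equation}\label{e:semi}
\begin{gathered}
|\eta|_{s,x'}\lesssim\br{x-x'}_s^{10}|\eta|_{s,x}\;,\qquad s^{j/2}|\nabla^jQ_{s/2}\eta(x)|\lesssim|\eta|_{s,x}\;,\\
|Q_{s-r}\eta|_{r,x}\lesssim1+(r/s)^{1/2}|\eta|_{s,x}\;.
\end{gathered}
\end{equation}
Since $F^0(\eta)=\int_0^1H^0(\lambda\eta)\eta\,d\lambda$ and $H^01=0$, Lemmas~\ref{l:loc} and~\ref{l:ch} give
\begin{equation}\label{e:Fbound}
s|F_s(\eta;x)|+s|F^0_s(\eta;x)|\lesssim\delta_s|\eta|_{s,x}\;.
\end{equation}

We say that $G(\eta;x)$ is $O_s(\lambda)$, of degree $\ell$, if for all $n,k\ge0$
\[
s^nD^nG(\eta;x;x_1,\dots,x_n)\prec\lambda\,|\eta|_{s,x}^\ell\prod_i\br{x_i-x}_s^{-k}\;.
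\]
Thus $sF_s=O_s(\delta_s)$. Such bounds multiply under products, and they pass to the components $G^j$ with a factor $(1+|j|)^{-2}$. By interpolation, if $G=O_s(\omega^{-1}\lambda)$ and $G\prec\lambda|\eta|_{s,x}^\ell$, then $G=O_s(\lambda)$.

Write $X_v^\circ$ for the mean-zero part of $X_v$, so that $X^\circ_\infty$ is the mean-zero free field.

\begin{lemma}\label{l:contr}
Let $G=O_r(\lambda)$ have degree $\ell$ and charge $j\ne0$. Then, for $v\in[0,\infty]$,
\[
\E G(\theta+X_v^\circ;x)\prec\lambda\Big(\frac r{r+\min(v,1)}\Big)^{\min(j^2,3/2)}|\theta|_{r,x}^\ell\;.
\]
\end{lemma}

\begin{proof}
Call the left hand side $Y(v)$. Since $\iint D^2G=-j^2\beta^2G$,
\[
\dot Y=-4\pi j^2(p_v(0)-1)Y+\tfrac12\iint\big(p_v(x_1-x_2)-p_v(0)\big)\,\E D^2G(\theta+X_v^\circ;x;x_1,x_2)\;.
\]
Here $4\pi(p_v(0)-1)\ge\max(1/v-4\pi,0)$ and $|p_v(x)-p_v(0)|\lesssim|x|^2/v^2$. The kernel $D^2G$ is again a local functional of charge $j$.

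Suppose the bound is known for all such functionals with some exponent $b$. Then the last term is at most of order $v^{-1}(r/v)^{1+b}$ for $r\le v\le1$, and $v^{-2}r^{1+b}$ for $v\ge1$. Integrating from $v=r$ gives the bound with exponent $\min(j^2,\frac32,b+\frac34)$. Start from $b=0$ and apply this twice.
\end{proof}

We call $G$ \emph{symmetric} if it is real, odd in $\eta$, and covariant under translations and the symmetries of the square. The force $F_s$ is symmetric, and so are the two marginal functionals
\[
V_s=\beta Q_s\sin(\beta Q_s\eta)\;,\qquad L_s=s(-\Delta)Q_{2s}\eta\;.
\]

\begin{lemma}\label{l:lin}
Let $G=O_r(\lambda)$ be symmetric of degree $\ell$, and let $R=s/r\in[2,\omega_s^{-1}]$. Then there are numbers $\tilde z,\tilde a\prec\lambda$ such that
\[
\big(R\,Q_{s-r}P_{s-r}G-\tilde zV_s-\tilde aL_s\big)(\eta;x)\prec\lambda R^{-1/2}|\eta|_{s,x}^{\ell+3}\;.
\]
\end{lemma}

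\begin{proof}
Put $X=X_{s-r}$, $\theta=Q_{s-r}\eta$ and $\tilde\theta=\theta-\theta(x)$. By \eqref{e:semi}, $\tilde\theta$ is of size $R^{-1/2}|\eta|_{s,x}$ at distance $\sqrt r$ from $x$, and it grows at most polynomially further out. We omit the powers of $|\eta|_{s,x}$ below.

The map $\theta\mapsto\E G^0(\theta+X;x)$ is odd and invariant under constant shifts. Taylor's formula in $\tilde\theta$ shows that it equals $(k*\theta)(x)$ up to an error $\prec\lambda R^{-3/2}$, where $k=\E DG^0(X)$. The kernel $k$ has zero integral and the symmetries of the square. Hence $k*\theta=\frac14\Delta\theta\int k|x|^2$ up to $\prec\lambda R^{-2}$, and $\int k|x|^2\prec\lambda r$.

By Lemma~\ref{l:contr}, the charges $|j|\ge2$ contribute $\prec\lambda R^{-3/2}$ in total. For $j=1$,
\[
\E G^1(\theta+X;x)=e^{i\beta\theta(x)}\Big(\E G^1(X;x)+\int_0^1\big(\tilde\theta,\E DG^1(b\tilde\theta+X;x)\big)\,db\Big)\;.
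\]
By the same lemma, the first term in the bracket is $\prec\lambda R^{-1}$ and the second is $\prec\lambda R^{-3/2}$. The first does not depend on $x$, and it is imaginary because $G$ is odd. So the charges $\pm1$ give a multiple of $\sin(\beta\theta(x))$.

It remains to apply $RQ_{s-r}$ and to replace $Q_{s-r}$ by $Q_s$ in the leading terms, which costs $\lambda R^{-1}$.
\end{proof}

\begin{proposition}\label{p:exp}
There are $\tilde z,\tilde a\prec\delta_s$ such that $sF_s=\tilde zV_s+\tilde aL_s+O_s(\omega_s^{1.2})$.
\end{proposition}

\begin{proof}
Use the second identity in \eqref{e:F} with $r=\max(\omega_s^{1/2}s,\e^2)$. By Lemma~\ref{l:loc}, \eqref{e:semi} and \eqref{e:Fbound}, $s$ times the integral is $O(\delta^2\omega^{-1/2}|\eta|_{s,x})$.

If $r=\e^2$, the first term is exactly a multiple of $V_s$, by \eqref{e:wick}. Otherwise Lemma~\ref{l:lin} applies to $G=rF_r$ and gives an error $\delta\omega^{1/4}=\omega^{1.22}$. Interpolation extends the bound to the derivatives.
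\end{proof}

\subsection{Kosterlitz's equations}

Let
\[
n_s=\exp\Big(-4\pi\int_s^\infty(p_v(0)-1)\,dv\Big)=2\int\cos(\beta Q_s\eta(0))\cos(\beta\bar\eta)\,d\gamma\;,
\]
and set $c_*=\lim_{s\to0}n_s/s$ and $\varkappa_s=e^{4\pi s}n_s/(c_*s)$. Then $1\le\varkappa_s\le1+Cs$. With $e(x)=\sqrt2\cos(2\pi x^{(1)})$, define
\[
z_s=-\frac{2e^{4\pi s}}{c_*}\int W_s\cos(\beta\bar\eta)\,d\gamma\;,\qquad a_s=\frac{e^{4\pi^2s}}{4\pi^2}\int(e,H_se)\,d\gamma\;,\qquad y_s=4\pi e^{-\gamma_E}z_s\;.
\]
At $s=\e^2$ one has $a=0$ and $y=y_0:=4\pi e^{-\gamma_E}\varkappa_{\e^2}g$. We now use the variable $\tau=1/\omega_s\in[T,T+N]$, where $N=\log\e^{-2}$, and we regard $y$ and $a$ as functions of $\tau$.

\begin{proposition}\label{p:KT}
One has $z_s-\varkappa_s\tilde z\prec\omega^{1.2}$ and $a_s-\tilde a\prec\omega^{1.2}$. Furthermore
\begin{equation}\label{e:ode}
\frac{dy}{d\tau}=-ay+e_1\;,\qquad\frac{da}{d\tau}=-y^2+e_2\;,\qquad|e_i|\lesssim\tau^{-2.16}+s\tau^{-1.9}\;.
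\end{equation}
\end{proposition}

\begin{proof}
If $G=O_s(\lambda)$, then
\begin{equation}\label{e:proj}
\int Ge^{\pm i\beta\bar\eta}d\gamma\prec\lambda s\;,\qquad\int D^2G(e,e)\,d\gamma\prec\lambda s\;,\qquad\int(e,DG\,e)\,d\gamma\prec\lambda s\;,
\end{equation}
where the last bound is for symmetric $G$. The first is Lemma~\ref{l:contr} with $v=\infty$. In the other two only $G^0$ contributes, so $e$ can be replaced by $e-e(x)$. For the third we also use that the averaged kernel is even.

Integrating by parts in $\bar\eta$ gives $z_s=2e^{4\pi s}(\beta c_*)^{-1}\int F_s(\eta;0)\sin(\beta\bar\eta)\,d\gamma$. Inserting Proposition~\ref{p:exp} here and in $a_s$ proves the first claim.

The normalisations of $z_s$ and $a_s$ cancel the contribution of $\CL$ in \eqref{e:pol}, so that
\begin{equation}\label{e:exact}
\dot z=\frac{e^{4\pi s}}{c_*}\int\|F_s\|^2\cos(\beta\bar\eta)\,d\gamma\;,\qquad\dot a=-\frac{e^{4\pi^2s}}{8\pi^2}\int D^2\|F_s\|^2(e,e)\,d\gamma\;.
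\end{equation}
Now $s^2F_s^2=(\tilde zV_s+\tilde aL_s)^2+O_s(\omega^{2.17})$. By \eqref{e:proj}, the remainder contributes $\prec\omega^{2.17}$ to $s\dot z$ and to $s\dot a$.

Only the cross term has charge $\pm1$. Write $\theta=Q_s\eta$. The covariance of $\theta(0)$ and $(-\Delta)Q_{3s}\eta(0)$ is $p_{2s}(0)-1$, so Gaussian integration by parts shows that the cross term contributes
\[
\varkappa_s\tilde z\tilde a\,\beta^2s\,(p_{2s}(0)-1)=\varkappa_s\tilde z\tilde a\,(1+O(s))
\]
to $s\dot z$.

The term $\|L_s\|^2$ contributes $O(s\tilde a^2)$ to $s\dot a$. The neutral part of $\|V_s\|^2$ is
\[
\frac{\beta^2}2\iint p_s(x-x')\cos\beta\big(\theta(x)-\theta(x')\big)\;.
\]
Let $\operatorname{Ein}(v)=\int_0^v(1-e^{-w})\,dw/w$. Under $\gamma$, the cosine has mean $e^{-2\operatorname{Ein}(|x-x'|^2/4s)}$, up to a relative error $O(|x-x'|^2)$. Differentiating twice in the direction $e$, the contribution to $s\dot a$ is therefore
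\[
(1+O(s))\,\frac{\beta^4\tilde z^2}2\int_0^\infty ve^{-v-2\operatorname{Ein}(v)}dv\;.
\]
The integrand is the derivative of $\frac12v^2e^{-2\operatorname{Ein}(v)}$, which tends to $\frac12e^{-2\gamma_E}$. As $\beta^4/4=16\pi^2$, this proves \eqref{e:ode}.
\end{proof}

\subsection{Tuning the coupling}\label{s:tune}

Since $|y|+|a|\prec\tau^{-0.97}$, integrating \eqref{e:ode} from $T+N$ gives
\begin{equation}\label{e:ric}
y^2=a^2+y_0^2+O(\tau^{-2.1})\;,\qquad\frac{da}{d\tau}=-a^2-y_0^2+O(\tau^{-2.1})\;.
\end{equation}
In the second equation we removed the error $s\tau^{-1.9}$ by modifying $a$ by $O(\tau^{-1.9})$. This modification is harmless in the present subsection.

In particular $a\ge-C\tau^{-1.1}$, and $a$ is decreasing in $\tau$ up to errors of that size. If $\max(a,y_0)\ge K/\tau$ at some $\tau\ge2T$, with $K$ a large constant, then the solution of \eqref{e:ric} blows up in $[\tau/2,\tau]$. This is impossible, so
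\begin{equation}\label{e:up}
y_0+|y|+|a|\lesssim1/\tau\qquad\text{for }2T\le\tau\le T+N\;.
\end{equation}
Next, $\int\cos(\beta\bar\eta)\,d\nu_1=e^{-4\pi(1-\e^2)}\m$. Expanding $e^{-W_1^c}$ to first order and using \eqref{e:TV}, we find
\begin{equation}\label{e:m}
\m=c\,y(T)+O(T^{-1.9})\;,\qquad c\asymp1\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:est}(b)]
Take $T=T_*$, so that equality holds in \eqref{e:Z} at some $\tau_1$. Differentiating Proposition~\ref{p:exp} at $\eta=0$ gives
\[
s\|H_s(0)\|\lesssim|y|+|a|+\tau^{-1.19}\;.
\]
By \eqref{e:up} we must have $\tau_1<2T$, and so $\max(a(\tau_1),y_0)\gtrsim T^{-0.99}$. By \eqref{e:ric} it follows that $|y(T)|\gtrsim T^{-0.99}$. On the other hand $|y(T)|\prec T^{-0.97}$. Since $\m\ge0$, the claim follows from \eqref{e:m}.
\end{proof}

From now on we work in the setting of Theorem~\ref{t:est}(c) and take $T=1/\m$. This lies in $[T_0,T_*]$ by part (b).

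By \eqref{e:up}, $y_0\lesssim1/N$. Hence \eqref{e:m} and \eqref{e:ric} give $y(T)\asymp a(T)\asymp1/T$ for small $\e$. Choose a constant $K\ge2$ with $1/a(T)<KT$. As long as $1/a\le K\tau$ and $\tau\le1/(2Ky_0)$,
\[
\frac d{d\tau}\frac1a=1+\frac{y_0^2+O(\tau^{-2.1})}{a^2}<2\;,
\]
so the bound $1/a\le K\tau$ persists. Together with \eqref{e:up}, this yields
\begin{equation}\label{e:asy}
y\asymp a\asymp1/\tau\qquad\text{for }\tau\le\min\{1/(2Ky_0),T+N\}\;.
\end{equation}

Let $\vartheta$ be a limit point of $Ny_0$. By \eqref{e:ric} and \eqref{e:up}, the functions $x\mapsto Na(T+N(1-x))$ converge on $[0,1)$ to $\vartheta\tan(\vartheta x)$. This limit is finite on $[0,1)$, and by \eqref{e:asy} it is unbounded as $x\to1$. Hence $\vartheta=\pi/2$, which means that $g\log(1/\e)\to e^{\gamma_E}/16$.

\subsection{Non-Gaussianity}

We show that every limit point $\mu$ satisfies Theorem~\ref{t:main}(c).

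We first check that $\nu_s$ is locally close to $\gamma$. Integration by parts gives
\begin{equation}\label{e:ibp}
\int\CL G\,d\nu_s=\tfrac12\int(F_s,DG)\,d\nu_s\;.
\end{equation}
Let $G=e^{i\eta(f)}$ with
\[
f=\beta q_s+j\beta q_s(\cdot-x)+\lambda s\Delta q_{3s}\;,\qquad j\in\{0,\pm1\}\;,\quad|x|/\sqrt s+|\lambda|\lesssim1\;.
\]
By \eqref{e:ibp} and \eqref{e:Fbound}, $\int(G-P_{Rs}G)\,d\nu_s=O(R\delta_s)$. For large $R$, the function $P_{Rs}G$ is uniformly small if $\int f\neq0$. If $\int f=0$, then by \eqref{e:subG} it is close in mean to the same constant under $\nu_s$ and under $\gamma$. Hence $\int G\,d(\nu_s-\gamma)\to0$ as $s\to0$, uniformly in $\e$. By \eqref{e:subG}, the same holds for the derivative in $\lambda$.

Let $M(v)=\int\cos(\beta Q_v\phi(0))\,d\mu_\e$ and $\Psi(v)=M(v)\exp(4\pi\int_v^1p_w(0)\,dw)$, so that $\Psi(v)\asymp M(v)/v$. Take $G=\cos(\beta Q_s\eta(0))$ in \eqref{e:ibp}. By \eqref{e:wick}, the left hand side equals $c\,s\,\Psi'(2s-\e^2)$ with $c\asymp1$. By Proposition~\ref{p:exp}, the right hand side is
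\[
-\frac\beta{2s}\Big(\int\sin(\beta Q_s\eta(0))\,Q_s(\tilde zV_s+\tilde aL_s)(0)\,d\nu_s+O(\omega_s^{1.19})\Big)\;.
\]
Under $\gamma$, the term with $L_s$ vanishes and the term with $V_s$ is $\tilde z$ times a positive quantity of order one. The previous paragraph and \eqref{e:asy} thus give $-\Psi'(v)\asymp\omega_v/v^2$ for small $v$, once $\e$ is small enough. Integrating and letting $\e\to0$ proves \eqref{e:AF}.

Now let $f$ be a real normalised Fourier mode with $-\Delta f=f/s$. The Cram\'er--Rao inequality and Theorem~\ref{t:est}(a) give $\int\eta(f)^2d\nu_s\ge(1-\delta_s)s$. Undoing the linear evolution, $\int\phi(f)^2d\mu\ge s/2$, which is half the free field variance. If $\nabla\phi$ were Gaussian, we would therefore have
\[
\Big(\int\cos(\beta Q_v\phi(0))\,d\mu\Big)^2\le\int\Big|\int e^{i\beta Q_v\phi(x)}dx\Big|^2d\mu\lesssim\int\frac{v\,dx}{v+|x|^2}\lesssim v\log(1/v)\;.
\]
This contradicts \eqref{e:AF}.

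\section{Uniqueness of the limit}\label{s:uniq}

To complete the proof of Theorem~\ref{t:est}(c), let $\mu,\mu'$ be two limit points with the same $m$, and let $T=1/m$. The density of $\nu_s$ at a given $\eta$ is the integral of the Mehler kernel against $\mu_\e$. This kernel and its derivatives are bounded and continuous in $\phi$. We thus obtain limiting flows $W_s,W'_s$ for $s\in(0,1]$. They solve \eqref{e:pol} and satisfy all the estimates above, with $y_0=0$.

Set $U=W-W'$, $\bar F=\frac12(F+F')$ and $\bar H=\frac12(H+H')$. Let $\CN(s)$ be the best constant in
\[
s|DU_s(\eta;x)|+s^2|D^2U_s(\eta;x,x')|\,e^{\br{x-x'}_s^{1/4}}\le\CN(s)\,|\eta|_{s,x}^{100}\;.
\]
By Lemma~\ref{l:loc} and \eqref{e:Fbound}, $\CN(s)\lesssim\delta_s$. We will show that $\CN=0$.

\begin{lemma}\label{l:crude}
Let $1\le R=s/r\le\omega_s^{-1}$. Then
\begin{equation}\label{e:crude}
s|DU_s|+s^2|D^2U_s|\,e^{K\br{x-x'}_s^{1/4}}\lesssim R\,\CN(r)\big(1+R^{-1/2}|\eta|_{s,x}\big)^{100}
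\end{equation}
holds with $K=1$, and with $K=20$ if $R$ is large. Furthermore, $sDU_s=O_s(\CN(s/2))$, of degree $100$.
\end{lemma}

\begin{proof}
By \eqref{e:pol}, $\partial_sU=\CL U-(\bar F,DU)$. Hence $U_s(\eta)=\E U_r(\eta_r)$, where $\eta_r$ solves \eqref{e:back} with $F$ replaced by $\bar F$. We apply Gronwall's lemma to this equation, noting that $\int_r^s\delta_v\,dv/v\lesssim\omega^{0.9}$.

First, the argument for \eqref{e:Fbound} gives $v|\bar F_v(\eta)|_{v,x}\le v+C\delta_v|\eta|_{v,x}$. Together with \eqref{e:semi}, this shows that every $L^p$ norm of $|\eta_r|_{r,x}$ is $O(1+R^{-1/2}|\eta|_{s,x})$. Second, Lemma~\ref{l:loc} gives, for the derivatives of $\eta_r(x)$ in $\eta$,
\begin{gather*}
|D\eta_r(x;x_1)-q_{s-r}(x-x_1)|\lesssim s^{-1}w_s(x-x_1)\;,\\
|D^2\eta_r(x;x_1,x_2)|\lesssim s^{-2}w_s(x-x_1)^{c}\,w_s(x-x_2)^{c}
\end{gather*}
for some $c>0$. The chain rule now yields \eqref{e:crude}. The decay improves for large $R$ because that of $D^2U_r$ is on the shorter scale $\sqrt r$.

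For the higher derivatives, take $r=s/2$ and $f=s\sum_j\lambda_j\boldsymbol\delta_{x_j}$ with $\lambda_j\in[-1,1]$. Let $\psi_v=\varphi(v/s)Q_{s-v}f$, where $\varphi$ is smooth, equals $1$ near $1$ and vanishes at $\frac12$. Then $\eta_v+\psi_v$ starts at $\eta+f$, ends at $\eta_r$, and solves the same equation with the additional drift
\[
\kappa_v=-s^{-1}\varphi'(v/s)Q_{s-v}f+\bar F_v(\eta_v+\psi_v)-\bar F_v(\eta_v)\;.
\]
Let $\mathcal Z_v$ be the Girsanov martingale that removes this drift. Since $U_v(\eta_v)$ is a martingale,
\[
U_s(\eta+f)=\E\,\mathcal Z_rU_r(\eta_r)=U_s(\eta)-\E\int_r^s\mathcal Z_v\,\big(DU_v(\eta_v),\kappa_v\big)\,dv\;.
\]
By Lemma~\ref{l:loc}, $\kappa_v$ and its $\lambda$-derivatives are $O(s^{-1}\sum_jw_s(\cdot-x_j)^{1/2})$. Differentiating in $\lambda$ therefore gives
\[
s^n|D^nU_s|\lesssim\CN(s/2)\max_j|\eta|_{s,x_j}^{100}\;.
\]
The decay in the diameter follows by interpolation with $D^2U_s$, as in Lemma~\ref{l:loc}.
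\end{proof}

Write $[y]=y-y'$, and similarly for other quantities. Let $\CN_*(s)=\CN(\omega_s^{1/2}s/2)$.

\begin{lemma}\label{l:diff}
One has $|[y]|+|[a]|\prec\CN_*$, as well as
\[
\CN\lesssim|[y]|+|[a]|+\omega^{0.1}\CN_*\;,\qquad|[e_i]|\lesssim(\tau^{-1.19}+s\tau^{-0.9})\,\CN_*\;.
\]
\end{lemma}

\begin{proof}
Subtract the two identities \eqref{e:F}, with $R=s/r=\omega^{-1/2}$. Since $[HF]=\bar H\,DU+D^2U\bar F$ and $\CN(v)\lesssim(v/r)\CN_*$, the integral contributes $\prec R\delta\,\CN_*|\eta|_{s,x}^{101}$ to $sDU_s$. Lemma~\ref{l:lin} applies to $G=rDU_r$. After interpolation we obtain
\begin{equation}\label{e:dexp}
sDU_s=\hat zV_s+\hat aL_s+O_s(\omega^{1/4}\CN_*)\;,
\end{equation}
with $\hat z,\hat a\prec\CN_*$ and a remainder of degree $103$. By \eqref{e:proj}, $\varkappa_s\hat z$ and $\hat a$ agree with $[z]$ and $[a]$ up to $\prec\omega^{1/4}\CN_*$. This gives the first claim.

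Now insert $[F^2]=2\bar F\,DU$ into \eqref{e:exact}. By \eqref{e:dexp} and Proposition~\ref{p:exp}, $s^2\bar F\,DU$ is the product of the two leading parts plus $O_s(\omega^{1.2}\CN_*)$. The computation in Proposition~\ref{p:KT}, polarised, gives the bound on $[e_i]$.

To bound $\CN$ we distinguish two cases. If $|\eta|_{s,x}\ge\omega^{-0.01}$, the right hand side of \eqref{e:crude} is $O(\omega^{1/2}\CN_*|\eta|_{s,x}^{100})$. Otherwise, the remainder in \eqref{e:dexp} and its first derivative are $\prec\omega^{0.22}\CN_*|\eta|_{s,x}^{100}$ in rescaled units. This derivative also obeys \eqref{e:crude} with $K=20$. The geometric mean of the two bounds, with weights $\frac{19}{20}$ and $\frac1{20}$, has the required decay and a factor smaller than $\omega^{0.1}$.
\end{proof}

\begin{proof}[Proof that $\mu=\mu'$]
Let $M=\sup_\tau\tau^{0.95}\CN$, which is finite. We first use $m=m'$ to bound $[y](T)$.

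Normalise $W_1,W_1'$ so that $\varrho=e^{-W_1}$ and $\varrho'=e^{-W_1'}$ are probability densities. Their logarithmic mean $\tilde\varrho=(\varrho'-\varrho)/U_1$ lies between them, so $\|\tilde\varrho-1\|_{L^1(\gamma)}\lesssim\delta_1$. Moreover,
\[
\int U_1\tilde\varrho\,d\gamma=\int U_1\cos(\beta\bar\eta)\tilde\varrho\,d\gamma=0\;.
\]
By the Poincar\'e inequality, $U_1$ has standard deviation $O(\CN(1))$ under each of $\gamma,\nu_1,\nu_1'$. These measures are close in total variation, so the first identity shows that its means are $O(\CN(1))$ too. The second identity and Cauchy--Schwarz then give
\[
|[y](T)|\lesssim\delta_1^{1/2}\CN(1)\le MT^{-1.4}\;.
\]

Let $I=y^2-a^2$, so that $dI/d\tau=2ye_1-2ae_2$ and $I\to0$ as $\tau\to\infty$. By \eqref{e:ode}, \eqref{e:asy} and Lemma~\ref{l:diff}, $|[I]|\lesssim M\tau^{-2.1}$. In particular, $[y]$ and $[a]$ are comparable up to an error $O(M\tau^{-1.1})$, and so $|[1/a](T)|\lesssim MT^{0.9}$.

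Since $\frac d{d\tau}(1/a)=1+(I-e_2)/a^2$, the same bounds give
\[
\Big|\frac d{d\tau}[1/a]\Big|\lesssim\tau^2\big(|[I]|+|[e_2]|\big)+\tau^3\big(|I|+|e_2|\big)|[a]|\lesssim M(\tau^{-0.04}+s\tau^{0.2})\;.
\]
Thus $|[1/a]|\lesssim M\tau^{0.96}$, and hence $|[y]|+|[a]|\lesssim M\tau^{-1.04}$. Lemma~\ref{l:diff} now gives $M\lesssim T_0^{-0.09}M$, so $M=0$. Therefore $\mu P_s=\mu'P_s$ for all $s>0$, and $\mu=\mu'$.
\end{proof}

\appendix
\section{Ginibre's inequality}

The following is Ginibre's inequality \cite{Gin}, in the version with phases due to \cite{MMP}.

\begin{lemma}\label{l:gin}
Let $(Y,\xi)$ be jointly centred Gaussian, with $Y\in C(\T^2)$ and $\xi\in\R$. For $h\in C(\T^2)$, let $\br\cdot_{g,h}$ be the expectation tilted by $\exp(g\int\cos\beta(Y+h))$. If $0\le g\le g'$, then
\[
|\br{e^{i\xi}}_{g,h}|\le\br{\cos\xi}_{g',0}\;.
\]
In particular, $\m$ is non-negative and non-decreasing in $g$.
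\end{lemma}

\begin{proof}
Let $(Y',\xi')$ be an independent copy and let $\vartheta\in\R$. Set $A_\pm=\frac\beta2(Y+h\pm Y')$ and $b_\pm=\frac12(\xi+\vartheta\pm\xi')$. The pairs $(A_+,b_+)$ and $(A_-,b_-)$ are independent and identically distributed, and
\begin{align*}
g'\cos\beta Y'+g\cos\beta(Y+h)&=(g'+g)\cos A_+\cos A_-+(g'-g)\sin A_+\sin A_-\;,\\
\cos\xi'-\cos(\xi+\vartheta)&=2\sin b_+\sin b_-\;.
\end{align*}
Expanding the exponential writes $\br{\cos\xi}_{g',0}-\br{\cos(\xi+\vartheta)}_{g,h}$ as an integral of squares against a positive measure. Optimising over $\vartheta$ proves the inequality. For the last claim, approximate the uniform mean by a Gaussian of large variance.
\end{proof}

\end{document}
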